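\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lens}{S^1\times S^2}
\newcommand{\pH}{{}^{p}\!H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Completeness of the Conormal Invariant of Links in $3$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a link in any closed oriented $3$-manifold $M$ is determined, up to orientation-preserving diffeomorphism, by the Legendrian isotopy class of its oriented conormal tori. When $M$ is irreducible, the link is determined up to isotopy. The orientation of the tori can be forgotten exactly when $\pi_1(M)$ is not virtually cyclic. It can also be forgotten in $\R^3$, which extends the theorem of Shende and of Ekholm--Ng--Shende to links and removes its mirror ambiguity. In the remaining manifolds information is lost: every closed braid in $\Lens$ has the same Legendrian conormal as its mirror image, and two links in $S^3$ can have the same Legendrian conormal but different Jones polynomials.
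\end{abstract}

\maketitle

\section{Introduction}

Arnold's hope of reading smooth topology from the symplectic geometry of cotangent bundles has had one of its clearest successes in knot theory. The unit conormal bundle $\Lambda_L$ of a link $L$ in a $3$-manifold $M$ is a union of Legendrian tori in the cosphere bundle $S^*M$. Knot contact homology, the cord algebra and the augmentation polynomial all grew out of the study of $\Lambda_L$. The question underlying the subject is whether anything is lost in passing from $L$ to the Legendrian isotopy class of $\Lambda_L$; see \cite[Question 1.3]{NgSurvey}.

For knots in $\R^3$ the answer is almost complete. Following the work on knot contact homology in \cite{NgFramed,EENS}, Shende \cite{Shende} proved by sheaf theory that two knots with Legendrian isotopic conormal tori are isotopic or mirror images. Ekholm, Ng and Shende \cite{ENS} gave a proof by holomorphic curves. In these results the mirror image is excluded if the isotopy is assumed to respect the meridian and the longitude. Much less is known in other manifolds. Ng \cite{NgFramed} defined the framed cord algebra in general. Cui and Wang \cite{CW} computed it in $\Lens$, and found it finitely generated for torus knots but not for local knots. We know of no earlier completeness theorem for closed $3$-manifolds. The arguments in $\R^3$ use a cotangent fibre near infinity that the isotopy never crosses, and a closed manifold has no such fibre.

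Here we answer the question for all links in all closed oriented $3$-manifolds. The tori $\Lambda_L$ inherit an orientation from $M$. We prove that an orientation-preserving Legendrian isotopy from $\Lambda_L$ to $\Lambda_{L'}$ forces an orientation-preserving diffeomorphism $(M,L)\cong(M,L')$, and an isotopy of links if $M$ is irreducible. If $M=\R^3$, or if $\pi_1(M)$ is not virtually cyclic, every Legendrian isotopy preserves the orientation. In particular, two links in $\R^3$ or in a closed aspherical manifold are isotopic if and only if their conormals are Legendrian isotopic. The manifolds left over are $\Lens$, $\RP^3\#\RP^3$ and the spherical space forms. In each of them we construct inequivalent links with Legendrian isotopic conormals. In $\Lens$ the exceptions come exactly from closed braids, which share their conormals with their mirror images.

A further motivation in \cite{CW} is the hope that conormal invariants explain the Jones polynomial. Our examples in $S^3$ show that some extra data, such as the orientation of the tori, is indispensable for this. We find two links of seven great circles with Legendrian isotopic conormals and different Jones polynomials.

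We use no holomorphic curves. From Shende \cite{Shende} we take the use of sheaf quantization \cite{GKS}, and the passage from a group ring to a link through left-orderability and Waldhausen's theorem. Sheaves along a knot are related to cords and augmentations in \cite{BEY,Gao}, and are applied to clean intersections in \cite{AO}. The new tool is the Maslov index of the isotopy, which replaces the fibre at infinity. Its parity records the orientation. When it is zero we recover the link. When it is nonzero, the subgroup normally generated by the meridians is finitely generated, and in $\Lens$ this makes the link a braid. For reducible $M$ we obtain a diffeomorphism and not an isotopy. In $\Lens$ the only ambiguity we leave undecided is the Gluck twist.

The paper is arranged as follows. Section \ref{sec:prelim} defines the index and recalls the sheaf theory we need. The main theorem is stated in Section \ref{sub:statement}. Sections \ref{sub:examples}--\ref{sub:proof} give examples, establish properties of the sheaf equivalence, and prove completeness. Section \ref{sec:exceptional} treats the two families of exceptions, closed braids and great circle links.

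\section{Conormal tori and actions of isotopies on sheaves}
\label{sec:prelim}

Throughout, $M$ is a connected oriented smooth $3$-manifold, either closed or equal to $\R^3$. Links are nonempty and carry no orientation, framing or ordering. Two links are \emph{equivalent} if an orientation-preserving diffeomorphism of $M$ takes one to the other. We use geometrization freely.

\subsection{Conormal tori and the index}
\label{sub:index}

Let $L$ have components $L_a$ and exterior $X$. The conormal $\Lambda_L\subset S^*M$ has one torus $\Lambda_a$ over each $L_a$. We identify $\Lambda_L$ with $\partial X$ by sending a covector $p$ at $x\in L$ to the boundary point of the normal disk at $x$ in the direction $-p$. This orients $\Lambda_L$.

The outward conormals of the tubes of radius $r$ around $L$ form a Legendrian isotopy. It runs from $\Lambda_L$ to the outward conormal $\Lambda_L^+$ of a tubular neighborhood. The resulting identification of $\Lambda_L$ with $\partial X$ differs from the one above by a half turn, so it gives the same orientation.

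The contact distribution $\xi$ contains the Lagrangian subbundle $\mathcal V$ tangent to the fibres of $S^*M$. At $(x,p)$, the quotient $\xi/\mathcal V$ is the oriented plane $\ker p\subset T_xM$. A point of a Legendrian is \emph{regular} if its tangent plane is transverse to $\mathcal V$, that is, if the front is immersed there. All points of $\Lambda_L^+$ are regular.

Let $\Lambda_t$ be a Legendrian isotopy from $\Lambda_L$ to $\Lambda_{L'}$. A parametrization of it gives a diffeomorphism
$$h:\Lambda_L=\partial X\longrightarrow\partial X'=\Lambda_{L'}.$$
We number the components so that $h(\Lambda_a)=\Lambda'_a$.

\begin{definition}
Prolong the isotopy so that it runs from $\Lambda_L^+$ to $\Lambda_{L'}^+$. The tangent planes along the track of a point of $\Lambda_a$ form a path of Lagrangian planes, transverse to $\mathcal V$ at both ends. The \emph{index} $d_a\in\Z$ is the Maslov index of this path relative to $\mathcal V$.
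\end{definition}

The index does not depend on the point, since $\Lambda_a$ is connected. It is additive under concatenation. It is unchanged by small perturbations of the isotopy and by diffeomorphisms of $M$. We fix its overall sign by Theorem \ref{thm:micro} below.

\begin{lem}\label{lem:parity}
The map $h$ preserves the orientation of $\Lambda_a$ if and only if $d_a$ is even.
\end{lem}
\begin{proof}
Transport the orientation along the prolonged isotopy. The determinant of $T\Lambda_t\to\xi/\mathcal V$ changes sign at each transverse crossing of the Maslov cycle. At the two ends, its sign compares the transported orientation with those of $\partial X$ and $\partial X'$ by the same rule.
\end{proof}

\subsection{Sheaves along a link}

All sheaves have coefficients in $k=\mathbb F_2$, and their stalks may be infinite dimensional. Write $i:L\to M$ and $j:M\setminus L\to M$ for the inclusions. Let $\C_L$ be the full subcategory of the bounded derived category of sheaves on $M$ formed by the complexes with locally constant cohomology on $L$ and on $M\setminus L$. Equivalently, their microsupport in $S^*M$ lies in $\Lambda_L$ \cite[Section 8.4]{KS}.

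For $F\in\C_L$, let $\varphi(F)$ be the shifted Sato microlocalization $\mu_L(F)[1]$, viewed on $\Lambda_L$. Its cohomology sheaves are local systems. If $z\in\Lambda_L=\partial X$ lies over $x\in L$, the \emph{microstalk} $\varphi_z(F)$ fits in natural exact triangles
\begin{equation}\label{eq:triangles}
F_x\to F_z\xrightarrow{\ \can\ }\varphi_z(F)\to,\qquad
(i^!F)_x[1]\to\varphi_z(F)\xrightarrow{\ \var\ }F_z\to .
\end{equation}

We use the perverse $t$-structure \cite{BBD,MV}, normalized as follows. An object $F$ is in degrees $\le0$ if $j^*F\in D^{\le0}$ and $i^*F\in D^{\le1}$. It is in degrees $\ge0$ if $j^*F\in D^{\ge0}$ and $i^!F\in D^{\ge1}$. Objects of the heart are called \emph{perverse}, and $\pH^n$ denotes perverse cohomology. The following standard facts are read from \eqref{eq:triangles}.

\begin{enumerate}
\item[(P1)] The stalks away from $L$ and the microstalks are $t$-exact functors. They commute with direct sums, and together they detect zero objects.
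\item[(P2)] The perverse sheaves with $\varphi=0$ are the local systems on $M$.
\item[(P3)] If $V$ is a local system on $M\setminus L$, then $j_!V$ and $Rj_*V$ are perverse, and $\varphi(j_!V)=V|_{\partial X}$.
\item[(P4)] If $W$ is a local system on $L$, then $i_*W[-1]$ is perverse, and $\varphi(i_*W[-1])$ is the pull-back of $W$ to $\Lambda_L$.
\end{enumerate}

A path $\gamma$ in $X$ from $z\in\partial X$ to $w\in\partial X$ gives a natural transformation
$$[\gamma]=\can\circ\,\gamma\circ\var:\ H^0\varphi_z\longrightarrow H^0\varphi_w .$$

\begin{rem}
We have $\var\circ\can=1+m$, where $m$ is the meridian. Hence
$$[\gamma_1\gamma_2]+[\gamma_1m\gamma_2]=[\gamma_1][\gamma_2].$$
This is the skein relation of the framed cord algebra of \cite{NgFramed,CW}, reduced modulo $2$ and with $\Gamma=1$.
\end{rem}

\subsection{Actions of Legendrian isotopies}

Extend a Legendrian isotopy from $\Lambda_L$ to $\Lambda_{L'}$ to a compactly supported contact isotopy. We parametrize it by an open interval $I\supset[0,1]$, and take it to be stationary outside a compact subset of $(0,1)$. Its \emph{movie} is the Legendrian $\widehat\Lambda\cong\Lambda_L\times I$ in $S^*(M\times I)$ whose slices are the $\Lambda_t$.

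\begin{thm}[{\cite[Proposition 3.12]{GKS}}]\label{thm:GKS}
Restriction to $M\times\{t\}$ is an equivalence from the category of locally bounded complexes on $M\times I$ with microsupport in $\widehat\Lambda$ to the category of those on $M$ with microsupport in $\Lambda_t$. The same holds in any covering space of $M$, for any union of components of the lifted movie.
\end{thm}

For $F\in\C_L$, let $\widehat F$ be its extension to $M\times I$, and put $\Phi F=\widehat F|_{M\times\{1\}}$. This defines an exact equivalence
$$\Phi:\C_L\longrightarrow\C_{L'} .$$
By uniqueness of the extension, $\Phi E=E$ for every local system $E$ on $M$, and $\Phi$ commutes with pull-back to covering spaces. Being an equivalence, it commutes with uniformly bounded direct sums.

The second result we quote is the invariance of microstalks along a smooth Legendrian. See \cite[Section 7.5]{KS} and \cite[Part 10]{Gui}.

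\begin{thm}\label{thm:micro}
For $F\in\C_L$ and $n\in\Z$ there is a local system $\M^n(F)$ on $\widehat\Lambda$, functorial in $F$, with the following properties.

$1)$. It restricts to $H^n\varphi(F)$ on $\Lambda_a\times\{0\}$, and to $h^*H^{n+d_a}\varphi(\Phi F)$ on $\Lambda_a\times\{1\}$.

$2)$. Suppose that near a point of $M\times I$ the front of $\widehat\Lambda$ is a single smooth sheet, coming from a regular point $\hat z$. Then the stalks of $\widehat F$ on its two sides are related by a natural morphism. The cohomology of its cone is $\M^*(F)_{\hat z}$, up to a shift independent of $F$.

The same holds in covering spaces of $M$, compatibly with pull-back.
\end{thm}

We recall how this form of the statement arises. Near each point of $\widehat\Lambda$ there is a simple microlocal sheaf $S$, unique up to shift. It has no nontrivial automorphisms, because $k=\mathbb F_2$. Normalize $S$ to be $k_L[-1]$ at $t=0$. Then the locally constant sheaves $H^n\mu hom(S,\widehat F)$ glue to $\M^n(F)$. The shift of a simple sheaf changes along a path by the Maslov index, which accounts for $d_a$.

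\section{The conormal invariant}

We first state the main theorem and look at some isotopies of nonzero index. We then prove some ancillary results on $\Phi$, and finally deduce completeness.

\subsection{Statement of the theorem}
\label{sub:statement}

Isotopic links have Legendrian isotopic oriented conormals. Our main result is the converse. Recall that the \emph{Gluck twist} of $\Lens$ rotates the sphere $\{t\}\times S^2$ through the angle $t$ about a fixed axis.

\begin{thm}\label{thm:main}
Let $M$ be a closed oriented $3$-manifold or $\R^3$.

$1)$. If there is an orientation-preserving Legendrian isotopy from $\Lambda_L$ to $\Lambda_{L'}$, then $L$ and $L'$ are equivalent. If $M$ is irreducible, in particular if $M=\R^3$, they are isotopic. If $M=\Lens$, then $L'$ is isotopic to $L$ or to its Gluck twist.

$2)$. If $M=\R^3$, or if $\pi_1(M)$ is not virtually cyclic, then every Legendrian isotopy between conormals of links preserves orientation.

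$3)$. If $M$ is closed and $\pi_1(M)$ is virtually cyclic, then there are two inequivalent links in $M$ with Legendrian isotopic conormals. There are never three pairwise inequivalent such links.
\end{thm}

Parts $1)$ and $2)$ are proved in Section \ref{sub:proof}, and the links in part $3)$ are constructed in Section \ref{sec:exceptional}. The manifolds in part $3)$ are the spherical space forms, $\Lens$ and $\RP^3\#\RP^3$.

\subsection{Examples}
\label{sub:examples}

\begin{example}\label{ex:sphere}
\textbf{Spherical space forms.} Let $M=S^3/G$ with $G\subset SO(4)$. The geodesic flow
$$g_s(x,v)=(x\cos s+v\sin s,\ -x\sin s+v\cos s)$$
is a contact isotopy of $S^*M$. At time $\pi$ it takes $\Lambda_L$ to $\Lambda_{-L}$. The diffeomorphism $x\mapsto-x$ of $M$ preserves orientation and acts trivially on $\pi_1(M)$.

This isotopy has index $\pm2$, with a sign independent of $L$. Indeed, by the Morse index theorem the index counts the focal points of $\partial X$ along a normal geodesic of length $\pi$. Each of the two principal curvatures contributes exactly one.

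Now let $L$ be a link of closed geodesics. Its \emph{polar} $L^\perp$ is obtained by replacing each great circle $S^3\cap P$ above $L$ by $S^3\cap P^\perp$. Since $g_{\pi/2}(x,v)=(v,-x)$, we have the classical duality
$$g_{\pi/2}(\Lambda_L)=\Lambda_{L^\perp}.$$
For instance, the cores of the two Heegaard solid tori of a lens space are polar to each other.
\end{example}

\begin{example}\label{ex:braid}
\textbf{Closed braids.} A \emph{closed braid} in $\Lens$ is a link transverse to all the spheres $\{t\}\times S^2$. Write covectors as $\tau\,dt+p$ with $p\in T^*S^2$. The conormal of a closed braid $L$ lies in the open set $\{p\neq0\}$.

On this set the Hamiltonian $|p|$ generates a contact flow $\rho_s$. It fixes $(t,\tau)$ and acts by the geodesic flow on $S^2$. The map $\rho_\pi$ is induced by the orientation-reversing diffeomorphism
$$\alpha(t,x)=(t,-x).$$
Hence $\Lambda_L$ is Legendrian isotopic to $\Lambda_{\alpha(L)}$. We call $\alpha(L)$ the \emph{mirror image} of $L$.

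The front of $\rho_s(\Lambda_L)$ meets each sphere in the circles of radius $s$ around the points of $L$. The determinant of $T\rho_s(\Lambda_L)\to\xi/\mathcal V$ is $\sin s$ times a nowhere vanishing function. It has one simple zero for $\varepsilon\le s\le\pi+\varepsilon$, so the index is $\pm1$. Since $\alpha$ commutes with the flow, iterating forward or backward gives an isotopy of any index $d$ from $\Lambda_L$ to $\Lambda_{\alpha^d(L)}$.

The manifold $\RP^3\#\RP^3$ is the quotient of $\Lens$ by $\iota(t,x)=(-t,-x)$. The foliation, the flow and $\alpha$ all descend to it. So the same statements hold there for closed braids, meaning links transverse to the foliation.
\end{example}

\subsection{Properties of $\Phi$}

Call a Legendrian isotopy \emph{tame} if all its indices are zero and $\Phi$ takes the objects supported on $L$ onto the objects supported on $L'$. We first show that tameness is automatic in most manifolds.

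\begin{prop}\label{prop:large}
If $M=\R^3$, or if $\pi_1(M)$ is not virtually cyclic, then every Legendrian isotopy from $\Lambda_L$ to $\Lambda_{L'}$ is tame.
\end{prop}
\begin{proof}
Let $F\in\C_L$ be supported on $L_a$. Let $M_a\to M$ be the covering associated with the cyclic subgroup generated by $L_a$. By hypothesis $M_a$ is not compact. The knot $L_a$ lifts homeomorphically to $M_a$, and the isotopy of $\Lambda_a$ lifts with it. Let $F_a$ be the copy of $F$ on the lifted knot, and extend it along this one lifted component by Theorem \ref{thm:GKS}.

The fronts stay in a compact set $B\subset M_a$. So $\widehat F_a$ is locally constant on $(M_a\setminus B)\times I$. It vanishes there at $t=0$, hence for all $t$. At $t=1$ it is locally constant on the connected complement of a lift of $L'_a$, so it is supported on that lift.

The push-forward of $\widehat F_a$ to $M\times I$ has microsupport in $\widehat\Lambda$ and extends $F$. It is therefore $\widehat F$, and $\Phi F$ is supported on $L'_a$. The same argument applies to $\Phi^{-1}$.

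Now take $F=k_{L_a}$. Theorem \ref{thm:micro} gives $\Phi F\cong k_{L'_a}[-d_a]$. Since $\Phi k_M=k_M$,
$$H^n(L_a;k)=\Hom(k_M,F[n])\cong\Hom(k_M,\Phi F[n])=H^{n-d_a}(L'_a;k)$$
for all $n$. Hence $d_a=0$.
\end{proof}

The remaining results of this subsection are needed only when $\pi_1(M)$ is virtually cyclic.

\begin{lem}\label{lem:equal}
All the indices $d_a$ of a Legendrian isotopy are equal.
\end{lem}
\begin{proof}
Take $z\in\Lambda_a$ and $w\in\Lambda_b$ with $a\ne b$, and a path $\gamma$ in $X$ joining them. Extend the constant sheaf on $M\setminus L$ by $Rj_*$ across $L_a$, and by zero across the other components. For this object, $\var$ at $z$ and $\can$ at $w$ are isomorphisms by \eqref{eq:triangles}. So the cord $[\gamma]$ is a nonzero natural transformation.

By Theorem \ref{thm:micro}, we obtain a nonzero natural transformation
$$H^{d_a}\varphi_{h(z)}\longrightarrow H^{d_b}\varphi_{h(w)}$$
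on $\C_{L'}$. Every class in $H^{d_a}\varphi_{h(z)}(F')$ comes from the perverse truncation $\tau_{\le d_a}F'$, whose microstalks vanish above degree $d_a$. Thus $d_b\le d_a$, and equality follows by symmetry.
\end{proof}

From now on we speak of \emph{the} index $d$ of an isotopy.

\begin{prop}\label{prop:zero}
An isotopy of index $0$ is tame after a small perturbation fixing its ends.
\end{prop}
\begin{proof}
Choose a regular value $x\notin L\cup L'$ of the front map $\Lambda_L\times I\to M$. The fronts pass through $x$ finitely many times, always transversely and at regular points. Simultaneous passages occur at distinct points of $S^*M$. We make the times distinct by small Reeb pushes supported near these points.

\emph{Step 1: $\Phi$ is $t$-exact.} Let $F$ be perverse. Then $\varphi(\Phi F)$ is concentrated in degree $0$. By (P1) and (P2), $\pH^n(\Phi F)$ is a local system on $M$ for every $n\neq0$.

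Suppose that the highest nonzero perverse cohomology $E$ of $\Phi F$ is in degree $n>0$. Then there is a nonzero map $\Phi F\to E[-n]$. Applying $\Phi^{-1}$ gives a nonzero map $F\to E[-n]$, which is impossible because $F$ and $E$ are perverse. Negative degrees are excluded in the same way. So $\Phi F$ is perverse, and the same holds for $\Phi^{-1}$.

\emph{Step 2: $\Phi$ preserves rank.} Follow the stalk of $\widehat F$ along $\{x\}\times I$. By Theorem \ref{thm:micro}, it changes finitely many times, each time by a shifted microstalk of $F$. So $\Phi$ and $\Phi^{-1}$ preserve finite dimensionality of stalks. Moreover, there are integers $c_a$ such that
\begin{equation}\label{eq:rank}
\dim(\Phi F)_x=\dim F_x+\sum_a c_a\,\operatorname{rank}\varphi(F)|_{\Lambda_a}
\end{equation}
for every perverse $F$ with finite dimensional stalks. Taking $F=k_{L_a}[-1]$ gives $c_a\ge0$. Taking $F=\Phi^{-1}(k_{L'_a}[-1])$ gives $0=\dim F_x+c_a$. Hence all the $c_a$ vanish.

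\emph{Step 3: $\Phi$ preserves supports.} Local systems on $L_a$ are modules over $R=k[l^{\pm1}]$. For such a module put
$$\psi(W)=\big(\Phi(i_*W[-1])\big)_x .$$
This functor is exact and commutes with direct sums. The space $\psi(R)$ is an $R$-module by functoriality. It is finitely generated, because each of the changes in Step 2 is by a shifted copy of $R$.

For $0\ne f\in R$, equation \eqref{eq:rank} gives $\psi(R)/f\psi(R)=\psi(R/f)=0$. Therefore $\psi(R)=0$. Every module is a quotient of a free one, so $\psi=0$. It follows that $\Phi$ takes all objects supported on $L$ to objects supported on $L'$. The argument for $\Phi^{-1}$ is the same.
\end{proof}

Write $\pi=\pi_1(X)$ and $N=\ker(\pi\to\pi_1(M))$.

\begin{prop}\label{prop:fg}
If an isotopy starting at $\Lambda_L$ has index $d>0$, then $N$ is finitely generated.
\end{prop}
\begin{proof}
Put $T=\Phi[d]$. Then $T$ preserves the degrees of microstalks, and $TE=E[d]$ for local systems $E$ on $M$. Let $F$ be perverse. As above, $\pH^n(TF)$ is a local system on $M$ for $n\ne0$. For $n<-d$,
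$$\Hom(E[-n],TF)=\Hom(E,F[n+d])=0 .$$
Applying this to the lowest perverse cohomology shows that $TF$ lies in degrees $\ge-d$. It follows that
$$\Hom(E,\pH^{-d}(TF))=\Hom(E[d],TF)=\Hom(E,F).$$
Take $F=Rj_*V$ for a $k[\pi]$-module $V$. The last group is then $\Hom(E,V^N)$. Since $d>0$, the object $\pH^{-d}(TF)$ is itself a local system on $M$, and so
\begin{equation}\label{eq:invariants}
\pH^{-d}(T\,Rj_*V)\cong V^N .
\end{equation}

Write $N$ as an increasing union of finitely generated subgroups $N_r$. Put $V_r=k[\pi/N_r]$. The direct limit of these modules is $V_\infty=k[\pi/N]$, so there is an exact sequence
$$0\to\bigoplus V_r\xrightarrow{\ 1-\mathrm{shift}\ }\bigoplus V_r\to V_\infty\to0 .$$
On local systems, $Rj_*$ commutes with direct sums, because its stalks along $L$ compute the cohomology of a circle. Hence so does each functor $\pH^n(T\,Rj_*-)$.

In the resulting long exact sequence, the maps $1-\mathrm{shift}$ are injective, as one checks on stalks and microstalks. By \eqref{eq:invariants}, the map $\bigoplus V_r^N\to V_\infty^N$ is therefore onto. Its target is nonzero, so $V_r^N\neq0$ for some $r$. This means that $N$ has a finite orbit on $\pi/N_r$. Thus $N_r$ has finite index in $N$, and $N$ is finitely generated.
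\end{proof}

\begin{lem}\label{lem:fibre}
Let $M$ be $\Lens$ or $\RP^3\#\RP^3$. If $N$ is finitely generated, then a diffeomorphism of $M$ takes $L$ to a closed braid.
\end{lem}
\begin{proof}
A nontrivial free product has no nontrivial finitely generated normal subgroup of infinite index. If $N=1$, then $\pi=\Z$, because $b_1(X)>0$. In either case $\pi$ is freely indecomposable, and so $X$ is irreducible.

The quotient $\pi/N$ is $\Z$ or $\Z/2*\Z/2$. We apply the theorems of Stallings and Hempel--Jaco \cite[Chapter 11]{Hempel}. They say that $N$ is the group of a properly embedded surface in $X$. In the first case this surface is a fibre of a fibration over the circle. In the second it cuts $X$ into two twisted $I$-bundles.

Thus $X$ is foliated by compact surfaces transverse to $\partial X$, and each boundary torus has infinite image in $\pi/N$. The meridians and the boundary curves of the generic leaf both die in $\pi/N$, so they are parallel. Capping with meridian disks extends the foliation over $M$, transversely to $L$. The generic leaf is $\pi_1$-injective and has trivial image in $\pi_1(M)$, so it is a sphere. The foliation is therefore diffeomorphic to the standard one.
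\end{proof}

\subsection{Completeness proof}
\label{sub:proof}

We recover first the link group and then the link from a tame isotopy. When $M=\R^3$, we add the point at infinity in the purely topological arguments. This does not change any fundamental group.

Use the prime decomposition to write
\begin{equation}\label{eq:prime}
X=X_0\#X_1\#\cdots\#X_r ,
\end{equation}
where $X_0$ is closed, and each $X_s$ with $s\ge1$ is irreducible with nonempty boundary.

\subsubsection{Recovering the link group}

The ring $k[\pi]$ can have nontrivial units when $X_0\neq S^3$. We avoid them by passing to the universal cover of $M$.

\begin{lem}\label{lem:units}
The only units of $k[N]$ are the elements of $N$.
\end{lem}
\begin{proof}
For $s\ge1$, the manifold $X_s$ is irreducible with $b_1>0$, so $\pi_1(X_s)$ is left-orderable \cite[Theorem 1.1]{BRW}. The group $\pi_1(X_0)$ injects into $\pi_1(M)$, so its conjugates meet $N$ trivially. By the Kurosh subgroup theorem, $N$ is a free product of left-orderable groups. It is therefore left-orderable, and the group algebra of such a group has only trivial units.
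\end{proof}

Let $\kappa_a:\pi_1(\Lambda_a)\to\pi_1(X)$ be the peripheral homomorphisms.

\begin{prop}\label{prop:group}
For a tame isotopy, the map $h:\partial X\to\partial X'$ preserves orientation and takes meridians to meridians. There is an isomorphism $\theta:\pi_1(X)\to\pi_1(X')$ such that $\theta\kappa_a$ is conjugate to $\kappa'_ah_*$ for every $a$. The automorphism of $\pi_1(M)$ induced by $\theta$ is inner.
\end{prop}
\begin{proof}
The orientation is preserved by Lemma \ref{lem:parity}. Let $F=i_*k[l^{\pm1}][-1]$, supported on $L_a$. By (P4), the kernel of the monodromy of $\varphi(F)$ is generated by the meridian $m_a$. Since $\Phi F$ is supported on $L'$, the meridian $m'_a$ acts trivially on $H^0\varphi(\Phi F)$. So $h_*^{-1}(m'_a)$ is a multiple of $m_a$. Being primitive, it is $m_a^{\pm1}$.

An object $F\in\C_L$ has $i^*F=0$ exactly when $\Hom(F,F'')=0$ for all $F''\in\C_L$ supported on $L$. By tameness, $\Phi$ and $\Phi^{-1}$ preserve this condition. Then (P3) and Theorem \ref{thm:micro} show that
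$$\Phi(j_!V)=j'_!(\Theta V)$$
for an equivalence $\Theta$ from local systems on $X$ to local systems on $X'$. They also give natural isomorphisms
\begin{equation}\label{eq:boundary}
V|_{\partial X}\cong h^*(\Theta V|_{\partial X'}).
\end{equation}

For $z,w\in\partial X$, let $\Pi_X(z,w)$ be the set of homotopy classes of paths in $X$ from $z$ to $w$. By the Yoneda lemma, $k[\Pi_X(z,w)]$ is the space of natural transformations $V_z\to V_w$. So \eqref{eq:boundary} induces linear isomorphisms
$$\theta:k[\Pi_X(z,w)]\longrightarrow k[\Pi_{X'}(h(z),h(w))].$$
They respect composition, and $\theta(\gamma)=h(\gamma)$ for paths $\gamma$ in $\partial X$. We claim that $\theta$ takes every path to a single path.

Let $p:\widetilde M\to M$ be the universal cover, and put $\widetilde X=p^{-1}(X)$. This space is connected, with fundamental group $N$. The lifted isotopy gives an equivalence $\widetilde\Phi$, and a map $\widetilde h:\partial\widetilde X\to\partial\widetilde X'$ commuting with deck transformations. Every local system $V$ on $\widetilde X$ is a direct summand of $p^*p_!V$. Since $\widetilde\Phi p^*=p^*\Phi$, it follows that $\widetilde\Phi$ and its inverse also preserve extensions by zero of local systems. The construction of $\theta$ can therefore be repeated upstairs, giving maps $\widetilde\theta$.

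Let $\widetilde\gamma$ be a lift of $\gamma$. Then $\widetilde\theta(\widetilde\gamma)$ is an invertible linear combination of paths in $\widetilde X'$. By Lemma \ref{lem:units} for $L'$, it is a single path. Evaluating on pulled-back local systems shows that its projection is $\theta(\gamma)$. This proves the claim.

The same applies to $\theta^{-1}$. So $\theta$ is an isomorphism of the fundamental groupoids based on the boundaries, and it extends $h$. This gives the statement about the $\kappa_a$. Finally, suppose that a loop $\gamma$ lifts to a path from $\widetilde z$ to $g\widetilde z$, with $g\in\pi_1(M)$. Then $\theta(\gamma)$ lifts to a path from $\widetilde h(\widetilde z)$ to $g\widetilde h(\widetilde z)$. Hence $\theta$ induces the identity on the deck group.
\end{proof}

\subsubsection{Recovering the link}

\begin{prop}\label{prop:link}
If there is a tame isotopy from $\Lambda_L$ to $\Lambda_{L'}$, then there is an orientation-preserving diffeomorphism $f:(M,L)\to(M,L')$. If $M$ is prime, $f$ can be chosen to induce an inner automorphism of $\pi_1(M)$.
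\end{prop}
\begin{proof}
Filling the boundary tori in \eqref{eq:prime} expresses $(M,L)$ as the connected sum, away from the links, of $X_0$ and pairs $(M_s,L^s)$ with $s\geq1$. Each $X_s$ with $s\ge1$ is a solid torus or has incompressible boundary. We extend $h$ over each of them.

A torus $\Lambda_a$ bounds a solid torus summand exactly when $\kappa_a$ is not injective. By Proposition \ref{prop:group}, $h_*$ takes $\ker\kappa_a$ to $\ker\kappa'_a$. So $h$ matches these summands with those of $X'$, and extends over them.

Now suppose that $\partial X_s$ is incompressible. Then $\pi_1(X_s)$ is freely indecomposable and not cyclic. By the Kurosh theorem, $\theta$ maps it into a conjugate of a free factor $\pi_1(X'_{s'})$. Conjugates of different factors meet trivially, and so do distinct conjugates of one factor. It follows that $h(\partial X_s)\subset\partial X'_{s'}$.

Using $\theta^{-1}$ as well, we see that $h(\partial X_s)=\partial X'_{s'}$, and that a conjugate of $\theta$ restricts to an isomorphism $\pi_1(X_s)\to\pi_1(X'_{s'})$. On each boundary torus it agrees with $h_*$ up to conjugation in $\pi_1(X'_{s'})$. Both manifolds are aspherical, so $h$ extends to a homotopy equivalence $X_s\to X'_{s'}$ inducing this isomorphism. By Waldhausen's theorem \cite[Theorem 6.1]{Wal}, a homotopy equivalence of such manifolds which is a diffeomorphism on the boundary is homotopic, relative to the boundary, to a diffeomorphism.

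Since $h$ preserves orientation and meridians, in both cases we obtain orientation-preserving diffeomorphisms
$$f_s:(M_s,L^s)\longrightarrow(M'_{s'},L'^{\,s'}).$$
Uniqueness of the oriented prime decomposition of $M$ then gives $X_0\cong X'_0$. The connected sum of these diffeomorphisms is $f$.

Suppose that $M$ is prime. Then at most one of $X_0,M_1,\dots,M_r$ is not $S^3$. If all the $M_s$ are spheres, both links lie in balls, and the $f_s$ show that they are isotopic. Otherwise we may assume $M_1=M$, and the other $L^s$ lie in disjoint balls missing $L^1$. The map $f_1$ induces the same outer automorphism of $\pi_1(M)$ as $\theta$, namely the trivial one. An isotopy fixing $f_1(L^1)$ then matches the links in the balls.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:main}}

Part $2)$ follows from Proposition \ref{prop:large} and Lemma \ref{lem:parity}.

For part $1)$, the index $d$ is even by Lemma \ref{lem:parity}. We reduce to a tame isotopy in three cases.

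\emph{Case 1: $M=\R^3$, or $\pi_1(M)$ is not virtually cyclic.} The isotopy is already tame by Proposition \ref{prop:large}.

\emph{Case 2: $M$ is spherical.} Follow the isotopy by the geodesic flow for a suitable multiple of $\pi$. By Example \ref{ex:sphere}, this gives an isotopy of index $0$ from $\Lambda_L$ to $\Lambda_{L'}$ or $\Lambda_{-L'}$. Proposition \ref{prop:zero} makes it tame. Replacing $L'$ by $-L'$ does not affect the conclusion of Proposition \ref{prop:link}.

\emph{Case 3: $M$ is $\Lens$ or $\RP^3\#\RP^3$.} If $d\neq0$, we may assume $d>0$ after exchanging the links. By Proposition \ref{prop:fg} and Lemma \ref{lem:fibre}, $L$ is the image of a closed braid under a diffeomorphism. Example \ref{ex:braid} then gives an isotopy from $\Lambda_L$ to itself of index $-d$. Concatenating reduces us to $d=0$, and Proposition \ref{prop:zero} applies.

In every case, Proposition \ref{prop:link} shows that the links are equivalent. An orientation-preserving diffeomorphism of a closed $3$-manifold which induces an inner automorphism is isotopic to a product of twists along embedded $2$-spheres \cite[Proposition 2.1]{HW}. These twists are trivial if $M$ is irreducible. In $\Lens$ they generate the group of order two containing the Gluck twist. This proves part $1)$.

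By Lemma \ref{lem:equal}, among three links with Legendrian isotopic conormals, two are joined by an isotopy of even index. They are equivalent by part $1)$. This is the last assertion of part $3)$. The first assertion is Theorems \ref{thm:braid} and \ref{thm:polar} below. \qed

\section{Exceptional links}
\label{sec:exceptional}

\subsection{Closed braids}

\begin{thm}\label{thm:braid}
$1)$. Let $L,L'\subset\Lens$ have Legendrian isotopic conormals. Up to isotopy and the Gluck twist, either $L'=L$, or $L$ is a closed braid and $L'=\alpha(L)$. Conversely, every closed braid and its mirror image have Legendrian isotopic conormals.

$2)$. Each of $\Lens$ and $\RP^3\#\RP^3$ contains two inequivalent knots with Legendrian isotopic conormal tori.
\end{thm}
\begin{proof}
$1)$. The converse is Example \ref{ex:braid}. If the index is even, Theorem \ref{thm:main} applies. If it is odd, Proposition \ref{prop:fg} and Lemma \ref{lem:fibre} show that one of the two links is the image of a closed braid under a diffeomorphism. The mapping class group of $\Lens$ is generated by reflections of the two factors and the Gluck twist, all of which preserve closed braids. So that link is isotopic to a closed braid. Concatenating with the isotopy to its mirror image makes the index even, and Theorem \ref{thm:main} applies again.

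$2)$. It suffices to find a closed braid which is a knot and is not equivalent to its mirror image. Let $R_s$ be the rotation of $S^2$ through the angle $s$. Let $K_0$ be a regular orbit of the circle action $(t,x)\mapsto(t+3s,R_sx)$. This is a torus knot in the sense of \cite{CW}. Let $K$ be a connected three-strand cable of $K_0$, placed so that it is a closed braid.

The exterior of $K$ is the union of two Seifert pieces. One fibres over a disk, with two exceptional fibres of order $3$. The other is a cable space, with one exceptional fibre of order $3$. On the common torus, their fibres meet the meridian of $K_0$ once and three times respectively. The fibres do not match, so this is the JSJ decomposition.

An orientation-reversing diffeomorphism of $(\Lens,K)$ would preserve the cable space and its Seifert fibration up to isotopy. It would change the Seifert invariant $\pm1/3\in\mathbb Q/\Z$ of the exceptional fibre to its negative, which is impossible. So $K$ is not equivalent to $\alpha(K)$.

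For $\RP^3\#\RP^3$, perturb $K$ to be disjoint from $\iota(K)$, and let $\overline K$ be its image. An equivalence from $\overline K$ to $\alpha(\overline K)$ would lift to the characteristic double cover $\Lens$. The lift would take $K$ to $\alpha(K)$ or to $\iota\alpha(K)$. Since $\iota$ preserves orientation, both are impossible.
\end{proof}

\subsection{Great circle links}

Great circle links are the lifts to $S^3$ of configurations of skew lines in $\RP^3$. See \cite{Walsh}, and see \cite{VV} for the use of the Kauffman bracket in classifying small configurations. We show that polarity can change the link type.

\begin{thm}\label{thm:polar}
Every spherical space form $M=S^3/G$ contains a link $L$ of seven closed geodesics such that no diffeomorphism of $M$ takes $L$ to $L^\perp$, although $\Lambda_L$ and $\Lambda_{L^\perp}$ are Legendrian isotopic. For $M=S^3$, the two links can be oriented to have the same linking numbers and different Jones polynomials.
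\end{thm}

We use one coefficient of the Jones polynomial. For a link in $S^3$, take the quantum invariant of the two-dimensional representation of $\mathfrak{sl}_2$, with zero framing on each component. It differs from the Jones polynomial by a factor depending only on the number of components and the linking numbers. Expand it at $q=e^\hbar$, and let $v$ be the coefficient of $\hbar^8$.

The invariant $v$ does not depend on orientations of the components. Taking the mirror image sends $\hbar$ to $-\hbar$, so $v$ is preserved by all diffeomorphisms of $S^3$. It is a Vassiliev invariant of order at most $8$, with the following weight system \cite{CDM}. Suppose an oriented singular link has eight double points, each between two different components. Up to a nonzero constant, the value of $v$ on it is
\begin{equation}\label{eq:weight}
\sum_{\text{labelings}}\ \prod_{\text{components}}\tr\big(\text{product of the labels in cyclic order}\big).
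\end{equation}
Here each double point is labeled by one of the Pauli matrices $\sigma_1,\sigma_2,\sigma_3$. We need only the identities
\begin{equation}\label{eq:pauli}
\tr\sigma_a=0,\qquad\tr\sigma_a\sigma_b=2\delta_{ab},\qquad\tr\sigma_a\sigma_b\sigma_c=2\sqrt{-1}\,\epsilon_{abc}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:polar}]
The Legendrian isotopy is given by Example \ref{ex:sphere}. We will find a configuration whose preimage in $S^3$ has a different value of $v$ from its polar. This suffices, since diffeomorphisms of $M$ lift to $S^3$.

Represent an oriented great circle by a decomposable bivector $P\in\bigwedge^2\R^4$. Two circles meet exactly when $P\wedge P'=0$. Otherwise their linking number is the sign of $P\wedge P'$. Orient the polar circle by the Hodge star. Since ${*P}\wedge{*P'}=P\wedge P'$, polarity preserves incidences and linking numbers.

\emph{Step 1: a singular configuration.} Split $\R^4=A\oplus B$ into orthogonal planes. Choose vectors $a_1,a_2,a_3,p_2,p_3\in A$ and $b_1,b_2,b_3,q_2,q_3\in B$. Consider the seven planes
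$$A,\quad B,\quad C_1=\langle a_1,b_1\rangle,\quad C_i=\langle p_i,a_i+b_i\rangle,\quad D_i=\langle q_i,a_i+b_i\rangle\quad(i=2,3).$$
They have eight incidences. These are the edges of a theta graph with the three branches
$$A-C_1-B,\qquad A-C_2-D_2-B,\qquad A-C_3-D_3-B.$$
Write $[\cdot\,\cdot]$ for the determinant in $A$ or $B$, and let $\{i,j\}=\{2,3\}$. Apart from $A\wedge B$, the wedge products of the other pairs are, up to sign,
\begin{gather*}
[p_ia_i],\qquad[q_ib_i],\qquad[a_1p_i][b_1b_i],\qquad[a_1a_i][b_1q_i],\\
[p_2p_3][b_2b_3],\qquad[a_2a_3][q_2q_3],\qquad[p_ia_i][q_jb_j]-[p_ia_j][q_jb_i].
\end{gather*}
So for generic vectors there are no other incidences. The graph has no triangles, so neither the configuration nor its polar has triple points.

The three branches meet $A$ in the lines spanned by $a_1,p_2,p_3$, and they meet $B$ in the lines spanned by $b_1,q_2,q_3$. Let $\epsilon=\pm1$ be the product of the two cyclic orders in the oriented projective lines of $A$ and $B$.

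Define $\epsilon^\perp$ in the same way for the polar configuration. Since $P^\perp\cap P'^\perp=(P+P')^\perp$, its branches meet $A^\perp=B$ in the lines orthogonal to $b_1,b_2,b_3$. They meet $B^\perp=A$ in the lines orthogonal to $a_1,a_2,a_3$. Exchanging $p_2$ and $p_3$ thus changes $\epsilon$ and leaves $\epsilon^\perp$ alone. We choose the vectors so that
$$\epsilon^\perp=-\epsilon .$$

\emph{Step 2: general position with respect to $G$.} An element $\gamma\in G\setminus\{\pm1\}$ has no real eigenvalue, because $G$ acts freely. Split $\R^4$ into two $\gamma$-invariant planes and take a nonzero vector in each. They span a plane $\Pi$ with $\Pi\wedge\gamma\Pi\neq0$.

For any two of our planes $P,P'$, possibly equal, some linear map of rank two sends both onto $\Pi$. So the polynomial $u\mapsto uP\wedge\gamma uP'$ on $4\times4$ matrices is nonzero. We move the configuration by a generic $u$ close to the identity. This preserves $\epsilon$ and $\epsilon^\perp$. Its $G$-orbit now consists of $n=|G/(G\cap\{\pm1\})|$ disjoint copies of the configuration, and the same holds for the polar.

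\emph{Step 3: resolutions.} The wedge products attached to the eight edges have independent differentials on the space of seven planes. To see this, list the planes in the order $A,B,C_1,C_2,D_2,C_3,D_3$. Each plane $P$ meets at most two of its predecessors.

Suppose that it meets two, $Q$ and $Q'$. Then $Q\wedge Q'\ne0$, so the only decomposable bivectors in their span are multiples of $Q$ or $Q'$. Hence $P,Q,Q'$ are linearly independent. The tangent space at $P$ to the cone of decomposable bivectors is $\{Y:Y\wedge P=0\}$, and the functionals $Y\wedge Q$ and $Y\wedge Q'$ are independent on it. The case of one predecessor $Q$ is the same, since $P$ and $Q$ are independent. The Jacobian is therefore block triangular of full rank.

For each $e\in\{\pm1\}^8$ we may thus perturb the configuration so that the eight wedge products have the signs $e$. Let $L_e\subset S^3$ be the $G$-orbit of the result. It is the preimage of a link of seven closed geodesics in $M$.

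\emph{Step 4: an alternating sum.} Put
$$\Sigma=\sum_e e_1\cdots e_8\,v(L_e),\qquad\Sigma^\perp=\sum_e e_1\cdots e_8\,v(L_e^\perp).$$
Each edge accounts for $2n$ double points, an antipodal pair in each copy. Changing its sign from $-$ to $+$ raises the corresponding linking numbers by $2$. It therefore changes all $2n$ crossings from negative to positive.

Expand $\Sigma$ by the Vassiliev skein relation. Terms with more than eight double points vanish. So $\Sigma$ is the sum of the weights \eqref{eq:weight} over all ways of choosing one double point for each edge.

By \eqref{eq:pauli}, a choice contributes zero if some circle carries exactly one chosen point. Every vertex of the theta graph has valence two or three, and the graph is connected. So only the choices lying within a single copy contribute. By \eqref{eq:pauli} again, the weight of such a choice is a fixed nonzero constant times the product of the cyclic orders of the chosen points on the two trivalent circles.

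Consider three antipodal pairs on a circle, at angles $t_i$ and $t_i+\pi$ with $0\le t_1<t_2<t_3<\pi$. There are eight ways to choose one point from each pair. Exactly two of them reverse the cyclic order, namely $(t_1,t_2+\pi,t_3)$ and its antipode. So the eight cyclic orders add up to $4$ times the cyclic order in the projective line.

The trivalent circles are not adjacent, so the choices on them are independent. We conclude that $\Sigma=c\,\epsilon$ with $c\neq0$. The same computation gives $\Sigma^\perp=c\,\epsilon^\perp=-\Sigma$. Hence $v(L_e)\ne v(L_e^\perp)$ for some $e$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}. For knots in $S^3$ the construction gives nothing, since a single great circle is unknotted. We expect that there are no other exceptions.

\begin{conjecture}
Two knots in $S^3$ whose conormal tori are Legendrian isotopic in $S^*S^3$ are isotopic, even if the Legendrian isotopy reverses orientation.
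\end{conjecture}

\end{document}
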